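# Stochastic 3D Navier–Stokes equations with transport noise: approximation and support theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study abstract hydrodynamical systems with Stratonovich transport noise, including the unmodified 3D Navier–Stokes equations. We determine the support of the law of every Leray martingale solution: it is the set of all paths satisfying the energy inequality. On the torus it suffices that the noise acts on finitely many Fourier modes generating $\mathbb Z^d$. This condition is sharp, and two suitably chosen Brownian motions are enough for $d=2,3$. The result also holds in bounded 2D and 3D domains with no-slip boundary conditions and nondegenerate noise. As a consequence, almost every trajectory accumulates exactly on an explicit ball of the energy space, however weak the noise.

## 1. Introduction

The aim of this paper is to describe the support of solutions to stochastic fluid equations which are not known to be well posed. We work with the abstract equation

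$$du+[Au+B(u,u)]\,dt=f\,dt+\sum_k S_ku\circ d\beta_k,\tag{1.1}$$

where the $S_k$ are skew-symmetric first order operators. The main example is the Navier–Stokes system with $S_ku=\Pi(b_k\cdot\nabla u)$, where $\Pi$ is the Leray projection and the fields $b_k$ are divergence free. For the origin of this model and its regularizing effects, see [22, 1] and the references therein.

By the theorem of Stroock and Varadhan [26], the support of a diffusion is the closure of the solutions of a control problem. Millet and Sanz-Solé [23] derived both inclusions from one Wong–Zakai type result and a change of measure. Chueshov and Millet [7] carried this out for 2D hydrodynamical systems and the 3D Leray $\alpha$-model, for noise without gradients and under an additional integrability assumption on the solution. Extensions to other well-posed equations are given in [21, 19]. For transport noise, Hofmanová, Leahy and Nilssen [16] construct weak solutions in dimensions two and three, and prove Wong–Zakai convergence in dimension two. These support and convergence theorems rely on uniqueness, and the closure of the controlled solutions is left implicit.

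For the 3D Navier–Stokes equations, the results we know concern additive noise and one-time marginals. See Flandoli [9] and Flandoli and Romito [11] for nondegenerate noise, and Shirikyan [25], who uses the Agrachev–Sarychev method [3], for finite-dimensional noise. For scalar equations with transport noise, reachability through the stochastic characteristics is used in [12]. This tool is not available for (1.1), because of the pressure. We are not aware of an earlier description of the support on path space for the 3D Navier–Stokes equations with transport noise.

We prove that **the energy inequality is the only constraint visible in the support**. Every Leray solution of (1.1) follows, with positive probability and any prescribed accuracy, every path which satisfies this inequality. The path need not solve any equation. In particular, the support does not depend on $B$, on the noise intensity, or on the choice of the solution. We also recover the Stroock–Varadhan description in terms of controlled solutions.

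A key ingredient is an effect of the pressure. The operators $b\cdot\nabla$ generate rearrangements, which have infinitely many invariants. We show that finitely many projected operators $\Pi(b\cdot\nabla)$ generate, in a suitable closure, all infinitesimal rotations of the energy space. The second ingredient is a relative energy estimate which does not depend on the size of the control. It replaces uniqueness.

Several tools are borrowed. The relative energy is that of weak–strong uniqueness. Brackets are produced by fast oscillations as in [20], with the boundary correctors of Kato [18]. Our change of measure is a feedback variant of that in [23], combined with perturbed test functions [24]. The algebraic argument borrows the isolation of transitions from quantum control [6] and is guided by the theory of finitary Lie algebras [4].

The paper is organized as follows. Section 2 describes the model. Section 3 states the approximation and support theorems and deduces the second from the first. Sections 4–6 prove the approximation theorem. Section 7 verifies the hypotheses for the Navier–Stokes equations.

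## 2. Description of the model

### 2.1. Deterministic analog

Let $(H,|\cdot|)$ be an infinite-dimensional real Hilbert space and $A$ a positive self-adjoint operator with compact inverse. Let $(e_j)$ be an orthonormal basis with $Ae_j=\lambda_je_j$ and $0<\lambda_1\le\lambda_2\le\cdots$. Let $P_N$ be the projection onto $H_N=\operatorname{span}(e_1,\dots,e_N)$. Set $V=Dom(A^{1/2})$, with scalar product $((\cdot,\cdot))$ and norm $\|\cdot\|$. The norm of $V'$ is $\|\cdot\|_*$.

We fix $f\in H$ and a linear space $\mathcal D\subset H$ containing every $e_j$. Its elements play the role of smooth fields. We put $\mathcal D_0=\mathcal D\cap V$.

**Condition (B).** *The map $B:H\times\mathcal D\to H$ is bilinear, and for $u\in H$ and $v,w\in\mathcal D$,*
$$[v]:=\sup_{|u'|\le1}|B(u',v)|<\infty,\qquad (B(u,v),w)=-(B(u,w),v).$$

For $v\in\mathcal D_0$ let $F(v)=f-Av-B(v,v)\in V'$. We use the spaces
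$$X=C([0,T];H)\cap L^2(0,T;V),\qquad Y=C([0,T];V').$$
Set
$$I_u(t)=|u(t)|^2+2\int_0^t\big(\|u\|^2-(f,u)\big)\,ds.$$
Let $\mathcal E(\xi)$ be the set of weakly continuous $u:[0,T]\to H$ such that $u\in L^2(0,T;V)$, $u(0)=\xi$ and

$$I_u(t)\le I_u(s)\quad\text{for $s=0$ and almost every $s$, and all }t\ge s.\tag{2.1}$$

Such paths belong to $Y$ and satisfy

$$|u(t)|^2+\int_0^t\|u\|^2ds\le|\xi|^2+T\|f\|_*^2.\tag{2.2}$$

Let $\mathcal E_=(\xi)$ consist of those $u\in\mathcal E(\xi)\cap X$ for which $I_u$ is constant.

**Lemma 2.1.** *Let $u_n\in\mathcal E(\xi_n)$, with $\xi_n\to\xi$ in $H$ and $u_n\to v$ in $Y$. Then $v\in\mathcal E(\xi)$. If $v\in\mathcal E_=(\xi)$, then $\sup_t|u_n-v|^2+\int_0^T\|u_n-v\|^2dt\to0$.*

*Proof.* By (2.2) and interpolation, $u_n\to v$ in $L^2(0,T;H)$. Along a subsequence, $|u_n(s)|\to|v(s)|$ for almost every $s$, and (2.1) passes to the limit by weak lower semicontinuity.

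If $I_v$ is constant, then $w=u_n-v$ satisfies
$$|w(t)|^2+2\int_0^t\|w\|^2\le|\xi_n|^2-|\xi|^2-2(w(t),v(t))+2\int_0^t\big[(f,w)-2((w,v))\big].$$
The right-hand side tends to $0$ uniformly in $t$. To see this, approximate $v$ and $f$ by $P_Nv$ and $P_Nf$ and use (2.2). ∎

### 2.2. Noise and diffusion coefficients

Let $(\beta_k)$ be finitely or countably many independent Brownian motions.

**Condition (S).** *The linear maps $S_k:V+\mathcal D\to H$ are skew-symmetric, $S_k\mathcal D\subset\mathcal D$, and $\sum_k|S_kv|^2\le K\|v\|^2$ for $v\in V$.*

No smallness of $K$ is required. The next condition deals with boundary layers. It holds with $C_n=\mathrm{Id}$ when $\mathcal D\subset V$.

**Condition (C).** *For every $m$ and every finite-dimensional $\mathcal G\subset\mathcal D$, there are linear maps $C_n:\mathcal G\to\mathcal D_0$ and numbers $\epsilon_n\to0$ such that, for large $n$ and all $g\in\mathcal G$, we have $S_kC_ng=S_kg$ for $k\le m$ and*
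$$|g-C_ng|+\sqrt n\,\|g-C_ng\|_*+\frac{\|C_ng\|+[C_ng]}{\sqrt n}\le\epsilon_n|g|.$$

Let $\mathfrak g$ be the Lie algebra of operators on $\mathcal D$ generated by the $S_k$.

**Condition (T).** *If $0\ne v\in\bigcup_NH_N$, $w\in V$, and $(Lv,w)=0$ for all $L\in\mathfrak g$, then $w\in\mathbb Rv$.*

By the Hahn–Banach theorem, (T) says that $\mathfrak gv$ is dense in $\{g\in V':\langle g,v\rangle=0\}$.

### 2.3. Basic problem

A *Leray solution* of (1.1) consists of a stochastic basis carrying the $\beta_k$ and an adapted process $u$ such that almost surely $u\in\mathcal E(u(0))$ and, for $\varphi\in\mathcal D_0$,

$$d(u,\varphi)=\Big[(f,\varphi)-((u,\varphi))+(B(u,\varphi),u)-\tfrac12\sum_k(S_ku,S_k\varphi)\Big]dt+\sum_k(S_ku,\varphi)\,d\beta_k.\tag{2.3}$$

In the examples below, Leray solutions are obtained by the usual Galerkin and compactness method (see [10, 22, 16]). The Galerkin approximations satisfy the energy equality pathwise, and (2.1) follows from Lemma 2.1. Our results apply to every Leray solution, however it is constructed.

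### 2.4. Approximate problem

A *control* is a finite family $h=(h_1,\dots,h_m)$ of smooth functions of time. The corresponding deterministic problem is

$$\partial_tu+Au+B(u,u)=f+\sum_{k\le m}h_k(t)S_ku.\tag{2.4}$$

Its Leray solutions are the $u\in\mathcal E(u(0))$ which satisfy (2.3) with the two sums replaced by $\sum_kh_k(S_ku,\varphi)\,dt$. In the examples they exist for every $h$, again by the Galerkin method. Let $\mathcal L(\xi)$ be the set of all such solutions with $u(0)=\xi$, for all controls.

## 3. Main results

We first state the approximation result.

**Theorem 3.1.** *Let (B), (S), (C) and (T) hold. Let $\xi\in H$, $v\in\mathcal E(\xi)$ and $\varepsilon>0$. There exist a control $h$ and numbers $\delta,p>0$ with the following properties.*

*(i) Every Leray solution of (2.4) with $|u(0)-\xi|\le\delta$ satisfies $\|u-v\|_Y<\varepsilon$.*

*(ii) Every Leray solution of (1.1) with $|u(0)-\xi|\le\delta$ a.s. satisfies $\mathbb P(\|u-v\|_Y<\varepsilon)\ge p$.*

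*If $v\in\mathcal E_=(\xi)$, the same holds with $\|u-v\|_Y$ replaced by $\sup_t|u-v|+\|u-v\|_{L^2(0,T;V)}$.*

**Theorem 3.2.** *Let (B), (S), (C) and (T) hold, and let $u$ be any Leray solution of (1.1) with $u(0)=\xi\in H$. The support of its law in $Y$ is*
$$\operatorname{supp}u=\mathcal E(\xi).$$
*If (2.4) has a Leray solution from $\xi$ for every control, this set is the closure of $\mathcal L(\xi)$ in $Y$. If $u\in\mathcal E_=(\xi)$ a.s., the support of its law in $X$ is $\mathcal E_=(\xi)$.*

For the Navier–Stokes equations in a domain $\mathcal O$, let $H$ be the usual space of solenoidal $L^2$ fields (with zero mean on the torus), and
$$A=-\nu\Pi\Delta,\qquad B(u,v)=\Pi(u\cdot\nabla v),\qquad S_kv=\Pi(b_k\cdot\nabla v).$$
The $b_k$ are smooth, divergence free, and satisfy $\sum_k\|b_k\|_\infty^2<\infty$.

**Theorem 3.3.** *For every $\nu>0$ and $f\in H$, Conditions (B), (S), (C) and (T) hold in each of the following cases.*

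*(a) $\mathcal O=\mathbb R^d/2\pi\mathbb Z^d$ with $d\ge2$, and the span of the $b_k$ contains $a\cos(l\cdot x)$ and $a\sin(l\cdot x)$ for all $l\in\mathcal K$ and $a\perp l$, where $\mathcal K\subset\mathbb Z^d\setminus\{0\}$ generates the group $\mathbb Z^d$.*

*(b) $\mathcal O$ is the same torus, and the span of the $b_k$ contains the two fields*
$$(1,2,3),\quad(\sin x_3+\cos x_2,\ \sin x_1+\cos x_3,\ \sin x_2+\cos x_1)\qquad(d=3),$$
*or the two fields $(1,2)$ and $(\sin x_2,\sin x_1)$ if $d=2$.*

*(c) $\mathcal O\subset\mathbb R^d$, $d=2,3$, is a smooth bounded connected domain with the no-slip condition. The $b_k$ belong to the space $\mathcal V$ of smooth solenoidal fields with compact support, and their span is dense in $\mathcal V$ for the uniform norm.*

To describe the marginals, set
$$\Psi(r)=\sup\{(f,\eta)-r\|\eta\|^2:\ \eta\in V,\ |\eta|=1\},\qquad r\ge0.$$
This function is continuous and strictly decreasing, and $\Psi(0)=|f|$. Its unique zero is
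$$R_*=\sup\{|v|:\ \|v\|^2\le(f,v)\}.$$
Every solution of $\dot r=\Psi(r)$ tends to $R_*$.

**Corollary 3.4.** *Let (B), (S), (C) and (T) hold.*

*(i) If $u$ is a Leray solution with $u(0)=\xi$, the support of the law of $u(T)$, for the norm of $H$, is the closed ball with centre $0$ and radius $r(T)$, where $\dot r=\Psi(r)$ and $r(0)=|\xi|$.*

*(ii) If $u$ is a Leray solution on $[0,\infty)$, then almost surely the set of limit points of $u(t)$ in $H$, as $t\to\infty$, is the closed ball with centre $0$ and radius $R_*$. This ball is the support of the marginal law of every stationary Leray solution.*

**Remark 3.5.** The lattice condition in (a) is sharp. Suppose that the $b_k$ are exactly the modes of a nonempty set $\mathcal K$ generating a proper subgroup. Take $f=0$ and $\xi\ne0$ with spectrum in that subgroup. The Galerkin method gives a solution whose spectrum stays there, whereas $\mathcal E(\xi)$ contains paths which leave it.

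For the 2D Navier–Stokes equations, Itô's formula gives $u\in\mathcal E_=(\xi)$, so the last assertion of Theorem 3.2 applies. On the torus, the proof of (T) uses only the noise, so the results also cover the Leray $\alpha$-model and hyperviscous equations.

We make no claim about uniqueness or regularity in 3D. Degenerate additive noise in 3D, and finite-dimensional noise in case (c), are not treated.

**Proof of Theorem 3.2.** The set $\mathcal E(\xi)$ is closed by Lemma 2.1, so it contains the support and the closure of $\mathcal L(\xi)$. The opposite inclusions are parts (ii) and (i) of Theorem 3.1. The same argument applies to the closed subset $\mathcal E_=(\xi)$ of $X$. ∎

For the corollary and for later use, observe the following. If $\eta$ is a continuous path in $V$ with $|\eta|=1$, and

$$\dot\rho=(f,\eta)-\|\eta\|^2\rho,\tag{3.1}$$

then $\rho\eta$ satisfies the energy equality. The function $\rho$ may change sign.

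**Proof of Corollary 3.4.** (i) Solutions of (3.1) satisfy $\frac d{dt}|\rho|\le\Psi(|\rho|)$ almost everywhere. By Lemma 4.1 below and weak lower semicontinuity, $|v(t)|\le r(t)$ for every $v\in\mathcal E(\xi)$.

By Theorem 3.1, it remains to show that endpoints of paths in $\mathcal E_=(\xi)$ are dense in the ball. Follow $\dot v+Av=f$ for a short time, which leads into $V$, and then follow a path $\rho\eta$. Fast transitions between two directions in $V$ change $\rho$ arbitrarily little. Hence $\rho(T)\eta(T)$ is a limit of such endpoints for every step function $\eta$ with values in $V$ and $|\eta|=1$, where $\rho(0)=|\xi|$.

Choose $\eta$ with $(f,\eta)-r\|\eta\|^2\ge\Psi(r)-\delta$ on $[0,T]$. Then $\rho(T)\ge r(T)-\delta T$. Inserting the value $e_N$ on a final interval of length $s/\lambda_N$ multiplies $\rho(T)$ by $e^{-s}$ in the limit $N\to\infty$. The last direction $\eta(T)$ is arbitrary. This proves (i).

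(ii) Since $|u(t)|\le r(t)\to R_*$, all limit points lie in the ball, and we may assume $R_*>0$. Fix $|\zeta|<R_*$ and $\varepsilon>0$. Choose $T$ such that $r(T)>|\zeta|$ when $r(0)=0$, and hence for every $r(0)$.

By the proof of (i) and Theorem 3.1, each $\xi$ has a neighbourhood from which $|u(T)-\zeta|<\varepsilon$ with probability bounded below. Conditioning on an initial event preserves Leray solutions. So for each compact $\mathcal C\subset H$ there is $p_{\mathcal C}>0$ such that
$$\mathbb P\big(|u(s+T)-\zeta|<\varepsilon\mid\mathcal F_s\big)\ge p_{\mathcal C}\,1_{\{u(s)\in\mathcal C\}},$$
whenever (2.1) holds a.s. from time $s$.

The integrals $\int_{iT}^{(i+1)T}\|u\|^2$ are a.s. bounded in $i$. By Fubini's theorem and Fatou's lemma there is $\theta$ such that, a.s., (2.1) holds from all times $\theta+iT$ and $\liminf_i\|u(\theta+iT)\|<\infty$. Balls of $V$ are compact in $H$, so the conditional Borel–Cantelli lemma gives $|u(\theta+iT)-\zeta|<\varepsilon$ infinitely often. Taking countably many $\zeta$ and $\varepsilon$ proves the first assertion. For a stationary solution, the same two facts identify the support of the marginal. ∎

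## 4. Preliminary step in the proof of Theorem 3.1

Call $\rho\eta$ a *regular path* if $\eta$ is smooth with values in the unit sphere of some $H_N$, and $\rho$ solves (3.1).

**Lemma 4.1.** *For $u\in\mathcal E(\xi)$ and $\varepsilon>0$, there is a regular path $v=\rho\eta$ with $\rho(0)=|\xi|$, $|v(0)-\xi|<\varepsilon$ and $\|u-v\|_Y<\varepsilon$.*

*Proof.* We store the energy not carried by $P_Nu$ in the single mode $e_{N+1}$. Set $\lambda=\lambda_{N+1}$, $\mu=|f-P_Nf|+1/N$, and
$$\Gamma(\phi)=2\lambda|\phi|^2-2\|\phi\|^2+2(f,\phi).$$
From (2.1),
$$e^{2\lambda t}I_u(t)\le I_u(0)+\int_0^t2\lambda e^{2\lambda s}I_u(s)\,ds.$$
Since $\|u\|^2\ge\|P_Nu\|^2+\lambda(|u|^2-|P_Nu|^2)$, this yields
$$|u(t)|^2\le E_0(t):=e^{-2\lambda t}|\xi|^2+\int_0^te^{-2\lambda(t-s)}\big[\Gamma(P_Nu)+2\mu|u|\big]ds.$$

Let $\kappa=\frac12\mu^2e^{-2\lambda T}$. Choose a smooth path $\phi$ in $H_N$ such that, uniformly on $[0,T]$,
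$$|\phi-P_Nu|\le1/N,\qquad|\phi|^2<|P_Nu|^2+\kappa,\qquad T|\Gamma(\phi)-\Gamma(P_Nu)|\le\kappa.$$
Let $E$ solve
$$\dot E=-2\lambda E+\Gamma(\phi)+2\mu\sqrt E,\qquad E(0)=|\xi|^2+\mu^2.$$
As long as $E\ge E_0$, Duhamel's formula gives $E-E_0\ge2\kappa-\kappa$. By continuity, $E\ge E_0+\kappa>|\phi|^2$ on $[0,T]$.

Define
$$\tilde\rho=\sqrt E,\qquad\eta=\tilde\rho^{-1}\Big(\phi+\sqrt{E-|\phi|^2}\,e_{N+1}\Big).$$
Then $\eta$ is a smooth unit path, and the equation for $E$ becomes
$$\dot{\tilde\rho}=(f,\eta)-\|\eta\|^2\tilde\rho+\theta,\qquad|\theta|\le2\mu.$$
Thus $\tilde\rho$ is bounded uniformly in $N$, and the solution of (3.1) with $\rho(0)=|\xi|$ satisfies $|\rho-\tilde\rho|\le\mu(1+2T)$. Moreover,
$$\|u-\tilde\rho\eta\|_*\le\|P_Nu-\phi\|_*+\lambda^{-1/2}(|u|+\tilde\rho).$$
Finally, $\phi(0)\to\xi$ and $E(0)-|\phi(0)|^2\to0$ as $N\to\infty$. It suffices to take $N$ large. ∎

An *admissible pair* $(v,L)$ consists of a smooth path $v$ in a finite-dimensional subspace of $\mathcal D_0$ and a finite sum $L(t)=\sum c_i(t)L_i$, with $c_i$ smooth and $L_i\in\mathfrak g$. We set
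$$g=\dot v-F(v)-Lv,\qquad\Lambda(v)=\exp\int_0^T[v]\,dt,$$
$$\mathfrak d(v,L)=\Lambda(v)\big(|v(0)-\xi|+\|g\|_{L^2(0,T;V')}\big).$$

**Proposition 4.2.** *For $u\in\mathcal E(\xi)$ and $\varepsilon>0$, there is an admissible pair with $\|u-v\|_Y<\varepsilon$ and $\mathfrak d(v,L)<\varepsilon$.*

*Proof.* Let $\rho\eta$ be given by Lemma 4.1 with a small accuracy $\varepsilon'$. Its initial error need not be small compared with $1/\Lambda$, so we insert an initial layer. Put
$$\Lambda_0=\exp\Big(1+(|\xi|+1+T|f|)\int_0^T[\eta]\,dt\Big),$$
and take $\delta<\min(1,\varepsilon',\varepsilon/4\Lambda_0)$.

Choose a unit vector $\eta_*\in\bigcup H_N$ with $\big||\xi|\eta_*-\xi\big|<\delta$, taking $\eta_*=\eta(0)$ if $\xi=0$. Then $|\xi|\,|\eta_*-\eta(0)|\le2\varepsilon'$, so we may assume $|\eta_*-\eta(0)|<1/2$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, with $\chi(0)=1$ and $\chi=0$ on $[1,\infty)$. Let $\eta_\tau(t)$ be the normalization of
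$$\eta(t)+\chi(t/\tau)(\eta_*-\eta(0)).$$
Let $\rho_\tau$ solve (3.1) for $\eta_\tau$, with an initial value $\rho_0$ within $\delta$ of $|\xi|$.

As $\tau\to0$ we have $\int[\eta_\tau]\to\int[\eta]$ and $\sup|\rho_\tau-\rho|\le\delta+o(1)$. For small $\tau$ and $\varepsilon'$, the path $v=\rho_\tau\eta_\tau$ therefore satisfies
$$\|u-v\|_Y<\varepsilon,\qquad\Lambda(v)\le\Lambda_0,\qquad|v(0)-\xi|<2\delta.$$
Solutions of (3.1) with different initial values have disjoint zero sets. We can thus choose $\rho_0$ so that $v(t)\ne0$ for almost every $t$.

The function $g_0=\dot v-F(v)$ is continuous in $V'$, and $\langle g_0,v\rangle=0$ by (3.1). Fix $\sigma>0$. For each $t$ with $v(t)\neq0$, Condition (T) gives $L_t\in\mathfrak g$ such that $\|g_0(s)-L_tv(s)\|_*<\sigma$ for $s$ near $t$. Cover the compact set $\{|v|\ge\sigma\}$ by finitely many of these neighbourhoods. Take subordinate smooth functions $\chi_i\ge0$ whose sum is at most $1$ and equals $1$ on that set. For $L=\sum\chi_iL_{t_i}$,
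$$\|g\|_*\le\sigma+1_{\{|v|<\sigma\}}\|g_0\|_*.$$
The right-hand side tends to $0$ in $L^2(0,T)$ as $\sigma\to0$, while $v$ stays fixed. ∎

## 5. Fast oscillations

**Proposition 5.1.** *For every admissible pair $(v,L)$ and $\varepsilon>0$, there is an admissible pair $(v',L')$ with $L'=\sum_{k\le m}h_k(t)S_k$ such that*
$$\sup_t|v-v'|<\varepsilon,\qquad\mathfrak d(v',L')<\mathfrak d(v,L)+\varepsilon.$$

*Proof.* Write $L$ as a finite sum of iterated brackets of $S_1,\dots,S_m$ with smooth coefficients. By induction on the total number of brackets, it is enough to remove one of them. So let $L=L_0(t)+c(t)[L_1,L_2]$. Set
$$U(t,\theta)=-2c\cos\theta\,L_1+\sin\theta\,L_2,\qquad v_1(t,\theta)=(-2c\sin\theta\,L_1-\cos\theta\,L_2)v.$$
Then $\partial_\theta v_1=Uv$, and the mean of $Uv_1$ over $\theta$ is $c[L_1,L_2]v$. Hence there is a smooth function $v_2$, periodic in $\theta$, with
$$\partial_\theta v_2=Uv_1-c[L_1,L_2]v.$$
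Both $v_1$ and $v_2$ take values in a finite-dimensional space $\mathcal G\subset\mathcal D$. With $C_n$ from (C) and $\theta=nt$, define
$$v^n=v+C_n(n^{-1/2}v_1+n^{-1}v_2),\qquad L^n=L_0+\sqrt n\,U.$$

The operator $L^n$ is a sum of products of $S_1,\dots,S_m$, so $L^nC_n=L^n$ on $\mathcal G$. With errors measured in $H$,
$$\dot v^n-\dot v=C_n(\sqrt n\,Uv+\partial_\theta v_2)+O(n^{-1/2}),$$
$$L^nv^n-Lv=\sqrt n\,Uv+\partial_\theta v_2+O(n^{-1/2}).$$
By (C), the difference of these two expressions tends to $0$ in $V'$, uniformly in $t$. Also $\|v^n-v\|+[v^n-v]\to0$ uniformly. Therefore $F(v^n)\to F(v)$ in $V'$ and $\Lambda(v^n)\to\Lambda(v)$. It follows that $\mathfrak d(v^n,L^n)\to\mathfrak d(v,L)$. ∎

## 6. Proof of the convergence result

**Proposition 6.1.** *Let $(v,L)$ be admissible with $L=\sum h_kS_k$, and let $R_0,\varepsilon>0$. There is $p>0$ such that every Leray solution of (1.1) with $|u(0)|\le R_0$ satisfies, with probability at least $p$,*

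$$\sup_t|u-v|\le2\Lambda(v)\big(|u(0)-v(0)|+\|g\|_{L^2(0,T;V')}\big)+\varepsilon.\tag{6.1}$$

*Every Leray solution of (2.4) satisfies (6.1) with $\varepsilon=0$.*

### 6.1. Relative energy

Let $z$ be a process in a finite-dimensional subspace of $\mathcal D_0$, with $dz=a\,dt+\sum_{k\le m}\sigma_k\,d\beta_k$. Put $\sigma_k=0$ for $k>m$, and
$$w=u-z,\qquad\gamma_k=\sigma_k-S_kz,\qquad g_z=a-F(z)-\tfrac12\sum_{k\le m}S_k^2z.$$
Expand $|w|^2=|u|^2-2(u,z)+|z|^2$. Use (2.1) for the first term, and (2.3) with the finite-dimensional Itô formula for the other two. By (B) and (S),

$$\begin{aligned}|w(t)|^2+2\int_0^t\|w\|^2ds\le{}&|w(0)|^2-2\int_0^t\big[(B(w,z),w)+\langle g_z,w\rangle\big]ds\\&+\sum_k\int_0^t\big[|\gamma_k|^2-c_k(S_kw,\gamma_k)\big]ds-2\sum_k\int_0^t(w,\gamma_k)\,d\beta_k,\end{aligned}\tag{6.2}$$

where $c_k=2$ for $k\le m$ and $c_k=1$ for $k>m$. Indeed, for $k\le m$ the drift terms involving $S_k$ are
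$$(S_ku,S_kz)-(w,S_k^2z)-2(S_ku,\sigma_k)+|\sigma_k|^2=|\gamma_k|^2-2(S_kw,\gamma_k).$$
For $k>m$, only $(S_ku,S_kz)=|\gamma_k|^2-(S_kw,\gamma_k)$ remains. By (S),

$$\sum_k\big[|\gamma_k|^2-c_k(S_kw,\gamma_k)\big]\le\|w\|^2+(K+1)\sum_k|\gamma_k|^2.\tag{6.3}$$

For a solution of (2.4), take $z=v$. The control terms cancel by skew-symmetry, and we obtain the first line of (6.2) with $g_z=g$. Gronwall's lemma proves the last assertion of Proposition 6.1.

### 6.2. The test process

Assume $\varepsilon\le1$. Increase $m$ if necessary, setting the new $h_k$ equal to zero, and let
$$\kappa_m=\int_0^T\sum_{k>m}|S_kv|^2dt.$$
Then $\kappa_m\to0$ as $m\to\infty$. By (2.2), there is a constant $R$, independent of $m$, with $|u|+|v|+1\le R$.

For $k\le m$ let $y_k=\beta_k-\int_0^\cdot h_k\,ds$, and define
$$\zeta=\sum_{k\le m}y_kS_kv+\frac12\sum_{k,l\le m}y_ky_lS_kS_lv,\qquad z=v+C_n\zeta.$$
Here $C_n$ corresponds to the span of all $S_kv(t)$ and $S_kS_lv(t)$. Let $\tau$ be the minimum of $T$ and the first time when $|y|=\delta$. We fix $\delta\le1$ so small that $|z-v|\le\varepsilon/2$ on $[0,\tau]$ for all large $n$. All estimates below hold on $[0,\tau]$. The constants $C$ may depend on $m$, but not on $n$ or on the solution.

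Put $\zeta_k=\partial\zeta/\partial y_k$. Itô's formula gives
$$\sigma_k=C_n\zeta_k,\qquad a=\dot v+C_n\Big(\partial_t\zeta-\sum_{k\le m}h_k\zeta_k+\frac12\sum_{k\le m}S_k^2v\Big).$$
For $k\le m$ we have $S_kz=S_k(v+\zeta)$, and so
$$\gamma_k=(C_n-I)\zeta_k+\frac12\sum_{l\le m}y_l[S_l,S_k]v+O(|y|^2).$$
The essential cancellation is $\sum_{k,l}y_ky_l[S_l,S_k]=0$. Together with (C), it gives
$$n\Big\|\sum_{k\le m}y_k\gamma_k\Big\|_*\le C\vartheta,\qquad\vartheta:=\epsilon_n+|y|+\epsilon_n\sqrt n\,|y|+n|y|^3.$$
Condition (C) also gives $\|z-v\|+[z-v]\le C\vartheta$, and hence $\|F(z)-F(v)\|_*\le C\vartheta$. Moreover, $\zeta_k-S_kv$, $\partial_t\zeta$ and $S_k^2(z-v)$ are $O(|y|)$ in $H$. Consequently,
$$\tilde g:=g_z+\sum_{k\le m}(h_k-ny_k)\gamma_k$$
satisfies

$$\|\tilde g-g\|_*\le C\vartheta,\qquad\sum_k|\gamma_k|^2\le2\sum_{k>m}|S_kv|^2+C\vartheta^2.\tag{6.4}$$

### 6.3. Change of measure

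By Girsanov's theorem there is a probability $\mathbb Q_n\sim\mathbb P$ under which
$$\tilde\beta_k=\beta_k-\int_0^{\cdot\wedge\tau}(h_k-ny_k)\,ds\quad(k\le m),\qquad\tilde\beta_k=\beta_k\quad(k>m)$$
are independent Brownian motions. Up to time $\tau$, $y$ coincides with the Ornstein–Uhlenbeck process $dy=-ny\,dt+d\tilde\beta$, $y(0)=0$. Its moments of order $q$ are $O(n^{-q/2})$, and it tends to $0$ uniformly on $[0,T]$ in probability. Therefore, uniformly over all solutions,

$$\mathbb E^{\mathbb Q_n}\int_0^\tau\vartheta^2dt\to0,\qquad\mathbb Q_n(\tau<T)\to0.\tag{6.5}$$

Rewrite (6.2) in terms of $\tilde\beta$. This replaces $g_z$ by $\tilde g$. Using (6.3), (6.4) and $|w|\le R$, we obtain for $t\le\tau$
$$|w(t)|^2\le|w(0)|^2+2\|g\|^2_{L^2(0,T;V')}+\Theta+2\int_0^t[v]\,|w|^2ds,$$
where
$$\Theta=2(K+1)\kappa_m+C\int_0^\tau(\vartheta+\vartheta^2)\,ds+2\sup_{t\le\tau}\Big|\sum_k\int_0^t(w,\gamma_k)\,d\tilde\beta_k\Big|.$$
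Doob's inequality, (6.4) and (6.5) give
$$\mathbb E^{\mathbb Q_n}\Theta\le2(K+1)\kappa_m+4R\sqrt{2\kappa_m}+o(1)\qquad(n\to\infty).$$

Choose $m$ large, and then $n$ large. With $\mathbb Q_n$-probability at least $1/2$ we have both $\tau=T$ and $\Lambda(v)^2\Theta\le\varepsilon^2/4$. On this event, Gronwall's lemma yields (6.1).

The Girsanov drift is bounded by $c=\sup|h|+n$, so $\mathbb E(d\mathbb Q_n/d\mathbb P)^2\le e^{c^2T}$. By Schwarz's inequality, the event has $\mathbb P$-probability at least $p=\frac14e^{-c^2T}$. This proves Proposition 6.1. ∎

**Proof of Theorem 3.1.** Propositions 4.2 and 5.1 give an admissible pair $(v',\sum h_kS_k)$ for which $\|v-v'\|_Y$ and $\mathfrak d$ are as small as we wish. Choose $\delta$ with $\Lambda(v')\delta$ small and apply Proposition 6.1. The last assertion follows from Lemma 2.1. ∎

## 7. Examples of models

We prove Theorem 3.3. Let $\mathcal D$ consist of the elements of $H$ which are smooth up to the boundary. Conditions (B) and (S) follow by integration by parts, with $[v]\le\|\nabla v\|_\infty$. On the torus, (C) is trivial.

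In case (c) we use Kato's corrector [18]. For $g\in\mathcal D$ and small $\delta$, there is a smooth solenoidal field $g_\delta$, equal to $g$ on $\partial\mathcal O$ and supported within distance $\delta$ of $\partial\mathcal O$, with $\|g_\delta\|_\infty\le C$ and $\|\nabla g_\delta\|_\infty\le C/\delta$. Poincaré's inequality in the boundary strip gives $\|g_\delta\|_*\le C\delta^{3/2}$. Set $C_ng=g-g_\delta$ on a basis of $\mathcal G$, with $\delta=n^{-2/5}$. Since the $b_k$ have compact support, (C) follows.

It remains to prove (T).

### 7.1. The periodic case

For $j\in\mathbb Z^d\setminus\{0\}$ let $E_j=\{\alpha e^{ij\cdot x}:\alpha\in\mathbb C^d,\ \alpha\cdot j=0\}$, and let $E_0=0$. Put $\mathbb V=\bigoplus_jE_j$, and let $\pi_j$ be the orthogonal projection of $\mathbb C^d$ onto $j^\perp$. An operator has *degree* $m$ if it maps each $E_j$ into $E_{j+m}$.

For $a\in\mathbb C^d$ with $a\cdot l=0$, the operator $S_{a,l}=\Pi(e^{il\cdot x}a\cdot\nabla)$ has degree $l$. It acts on $E_j$ by $\alpha\mapsto i(a\cdot j)\pi_{j+l}\alpha$, and its adjoint is $-S_{\bar a,-l}$. We use only the following property.

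**(K)** *There are a finite symmetric generating set $\mathcal K$ and a family $\mathcal S\subset\mathfrak g+i\mathfrak g$ of operators $S_{a,l}$, $l\in\mathcal K$, stable under $(a,l)\mapsto(\bar a,-l)$. For each $l\in\mathcal K$ and each $j$ not parallel to $l$, some $S_{a,l}\in\mathcal S$ has $a\cdot j\ne0$.*

This is clear in case (a). In case (b), commutation with the constant field $\omega$ multiplies $S_{a,l}$ by $i\omega\cdot l$. These numbers are distinct for the $2d$ wave vectors of the second field, so interpolation separates its Fourier components. For example, when $d=3$ and $l=(1,0,0)$, we get $a=\frac12(0,-i,1)$, and $a\cdot j=0$ only if $j\parallel l$. The other components are similar. The use of translations to separate modes also appears in [2].

We record two facts about $S=S_{a,l}$. First,

$$S:E_j\to E_{j+l}\ \text{ is bijective if }\ a\cdot j\ne0\ \text{ and }\ j\cdot(j+l)\ne0.\tag{7.1}$$

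If $a\cdot j\neq0$ and $j\cdot l\ge0$, this applies at every point $j+nl$, $n\ge0$.

Second, for $j\nparallel l$ we have $\pi_j\pi_{j\pm l}\pi_j=\pi_j-|j\pm l|^{-2}\pi_jl\otimes\pi_jl$. Hence $D=[S^*,S]$ acts on $E_j$ by

$$D=\frac{4\,|a\cdot j|^2\,(j\cdot l)}{|j-l|^2|j+l|^2}\ \pi_jl\otimes\pi_jl=O(|j|^{-1}).\tag{7.2}$$

It vanishes on $E_j$ if $j\parallel l$. Without the Leray projection, $D$ would be zero.

**Lemma 7.1.** *A nonzero subspace $\bigoplus_jU_j$, with $U_j\subset E_j$, which is invariant under $\mathcal S$ equals $\mathbb V$.*

*Proof.* Join $j$ and $j+l$, for $l\in\mathcal K$, if $j\nparallel l$ and $j\cdot(j+l)\ne0$. By (7.1), $\dim U_j$ is constant on connected components of this graph.

For large $|j|$, the points $j$ and $j+l$ are always connected. Indeed, if $j\parallel l$, use the path $j,\ j+l',\ j+l'+l,\ j+l$ with $l'\nparallel l$. Since $\mathcal K$ generates $\mathbb Z^d$ and $d\ge2$, all sufficiently distant points lie in one component. Any $j\ne0$ reaches this component along a ray $j+nl$ with $l\nparallel j$ and $j\cdot l\ge0$. Thus $\dim U_j$ is a positive constant.

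Choose $j$ such that $j\cdot l\ne0$ and $\pi_jl\cdot\pi_jl'\ne0$ for all $l,l'\in\mathcal K$. This excludes only the zeros of finitely many nonzero polynomials. By (7.2), $U_j$ is invariant under every $\pi_jl\otimes\pi_jl$. The vectors $\pi_jl$ span $j^\perp$, so $U_j$ contains one of them, and then all of them. Hence $U_j=E_j$. ∎

Let $\mathfrak h$ be the complex Lie algebra generated by $\mathcal S$. It is graded by the degree, stable under adjoints, and skew for the bilinear form $\langle u,v\rangle=\int u\cdot v$.

Let $\mathfrak f$ be the span of the homogeneous operators $N$ with the following two properties:

- $N$ vanishes on all but finitely many $E_j$;
- on each finite sum of spaces $E_j$, $N$ agrees with an element of $\mathfrak h$ of the same degree.

Then $\mathfrak f$ is a graded Lie algebra of skew operators, stable under adjoints and complex conjugation, and $[\mathfrak h,\mathfrak f]\subset\mathfrak f$. Write $(x\wedge y)u=\langle y,u\rangle x-\langle x,u\rangle y$.

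**Proposition 7.2.** *We have $x\wedge x'\in\mathfrak f$ for all real orthogonal $x,x'\in\mathbb V$.*

This implies (T). Indeed, if $v\neq0$ and $x\perp v$ are real elements of $\mathbb V$, then $(x\wedge v)v=|v|^2x$. So $x=Lv$ for some $L\in\mathfrak h$, and the real part of $L$ belongs to $\mathfrak g$.

*Proof.* **Step 1: $\mathfrak f\neq0$.** Choose $S=S_{a,l}\in\mathcal S$ and $j$ with $a\cdot j\ne0$ and $j\cdot l>0$. Then $D\ne0$ on $E_j$. If $[D,S]$ were zero, (7.1) would carry a nonzero eigenvalue of $D$ to every $E_{j+nl}$, contradicting (7.2). So $[D,S]\ne0$.

The operator $D$ is self-adjoint on each $E_j$. Decompose $S=\sum_\omega S^\omega$, where $S^\omega$ is the part of $S$ which shifts the eigenvalues of $D$ by $\omega$. Some $S^\omega$ with $\omega\neq0$ is nonzero. By (7.2), it vanishes on $E_j$ for large $j$. On a finite sum of spaces $E_j$, only finitely many values of $\omega$ occur. There, by Lagrange interpolation, $S^\omega$ equals a polynomial in $\operatorname{ad}D$ applied to $S$. Hence $S^\omega\in\mathfrak f$.

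**Step 2: elements of large degree.** Let $w\in\mathbb V$ and $N\in\mathfrak f$ be homogeneous, with $0\ne Nw\in E_j$. We claim that there are $M\in\mathfrak f$ of arbitrarily large degree with $Mw\ne0$.

Take $S=S_{a,l}\in\mathcal S$ with $a\cdot j\ne0$ and $j\cdot l\ge0$. Let $i_0$ be the largest $i$ such that $NS^iw\ne0$. For $n\ge i_0$,
$$\big((\operatorname{ad}S)^nN\big)w=S^{n-i_0}\sum_{i\le i_0}(-1)^i\binom ni S^{i_0-i}NS^iw.$$
The sum lies in $E_{j+i_0l}$ and is a polynomial in $n$ with nonzero leading coefficient. By (7.1), the right-hand side is nonzero for large $n$. This proves the claim.

**Step 3: the associative algebra.** Let $\mathcal A$ be the associative algebra, without unit, generated by $\mathfrak f$. It is graded and stable under adjoints, and $[\mathfrak h,\mathcal A]\subset\mathcal A$. We show that $\mathcal A$ contains every operator $u\mapsto(u,x')x$ with $x,x'\in\mathbb V$.

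The degree zero part $\mathcal A_0$ contains $N^*N$ for homogeneous $N\in\mathfrak f$. It also contains the spectral projections of its self-adjoint elements for nonzero eigenvalues. Let $q\in\mathcal A_0$ be a nonzero orthogonal projection of minimal rank. Then $q\mathcal A_0q=\mathbb Cq$. An element $c\in q\mathcal Aq$ of nonzero degree is nilpotent and satisfies $c^*c\in\mathbb Cq$, so it vanishes. Thus

$$q\mathcal Aq=\mathbb Cq.\tag{7.3}$$

Fix a nonzero homogeneous $w$ with $qw=w$. Since $q\in\mathcal A$, some homogeneous $N\in\mathfrak f$ has $Nw\neq0$. By Step 2 and (7.3), there are $c_n\in\mathcal Aq$, with degrees tending to infinity, such that $c_n^*c_n=q$.

Let $S\in\mathcal S$ and $D=[S^*,S]$. Then
$$c_n^*Dc_n=c_n^*[D,c_n]q+qDq.$$
The left-hand side tends to $0$ by (7.2), and the first term on the right lies in $\mathbb Cq$ by (7.3). Hence $qDq\in\mathbb Cq$.

Put $S_0=qSq$. Since $(1-q)Sq=[S,q]q\in\mathcal Aq$, and likewise for $S^*$, (7.3) gives
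$$[S_0^*,S_0]\in qDq+\mathbb Cq=\mathbb Cq.$$
Taking the trace shows that $S_0$ is normal. It has nonzero degree, so it is also nilpotent. Therefore $S_0=0$ and $Sq\in\mathcal Aq$.

For $c\in\mathcal A$ we now have $Scw=[S,c]w+cSqw\in\mathcal Aw$. By Lemma 7.1, $\mathcal Aw=\mathbb V$. By (7.3), $q\mathbb V=\mathbb Cw$. The products $cqc'^*$, with $c,c'\in\mathcal A$, give all the required operators.

**Step 4: conclusion.** Let $\mathbb V_J=\bigoplus_{j\in J}E_j$, where $J$ is finite and symmetric. By Step 3, finitely many homogeneous elements $N_i\in\mathfrak f$ generate an associative algebra $\mathcal A'$ containing all maps $c_x:u\mapsto\langle w,u\rangle x$ with $x\in\mathbb V_J$.

By Step 2, choose $M\in\mathfrak f$ with $y=Mw\ne0$, of such large degree that $y\perp\mathbb V_J$ and $\mathcal A'M\mathcal A'=0$. For $c\in\mathcal A'$ set $M_c=cM+Mc^t$, where the transpose refers to $\langle\cdot,\cdot\rangle$. Then
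$$M_{N_i}=[N_i,M],\qquad[N_i,M_c]=M_{N_ic}.$$
Hence $M_c\in\mathfrak f$ for every $c\in\mathcal A'$. Since $M_{c_x}=-x\wedge y$, we get $x\wedge y\in\mathfrak f$ for all $x\in\mathbb V_J$. By conjugation, also $x\wedge\bar y\in\mathfrak f$. For real orthogonal $x,x'\in\mathbb V_J$,
$$[x\wedge y,\ x'\wedge\bar y]=|y|^2\,x'\wedge x.$$
As $J$ is arbitrary, the proof is complete. ∎

### 7.2. The no-slip case

Let $v\ne0$ be a finite sum of Stokes eigenfunctions. It is smooth in $\overline{\mathcal O}$, real analytic in $\mathcal O$, and zero on $\partial\mathcal O$. Let $w\in V$ be orthogonal to $\mathfrak gv$. Write $\nabla_b=b\cdot\nabla$ and $Q=I-\Pi$.

For $b,c$ in the span of the $b_k$, the generators and their first brackets give
$$(\nabla_bv,w)=0,\qquad(\Pi\nabla_bv,\Pi\nabla_cw)=(\Pi\nabla_cv,\Pi\nabla_bw).$$
By density these identities hold for all $b,c\in\mathcal V$. Since $[b,c]\in\mathcal V$,
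$$(\nabla_bv,\nabla_cw)-(\nabla_cv,\nabla_bw)=(\nabla_{[b,c]}v,w)=0.$$
Subtracting, we obtain

$$(Q\nabla_bv,Q\nabla_cw)=(Q\nabla_bw,Q\nabla_cv),\qquad b,c\in\mathcal V.\tag{7.4}$$

Let $G$ be the symmetric Neumann function of $\mathcal O$. It differs from the Newtonian kernel by a real analytic function on $\mathcal O\times\mathcal O$. For a matrix $M$, put $\ell_M(\xi)=\xi\times M^T\xi$; this is a scalar if $d=2$. Let $M=(\partial_jv_i)$ and $N=(\partial_jw_i)$.

If $b=\operatorname{curl}\psi$ and $h$ is smooth, then $\int\nabla h\cdot\nabla_bv=\pm\int\psi\cdot\ell_{M(x)}(\partial)h$, with a sign fixed by the convention for the curl. For fields $g,g'$ with disjoint compact supports,
$$(Qg,Qg')=\iint\partial_{x_i}\partial_{y_j}G\;g_i(x)g_j'(y)\,dx\,dy.$$
Taking $b$ and $c$ to be curls with disjoint supports in (7.4), we deduce for almost every $(x,y)$ that

$$\mathcal N_{v,w}(x,y)=\mathcal N_{w,v}(x,y),\qquad\mathcal N_{v,w}:=\big[\ell_{M(x)}(\partial_x)\otimes\ell_{N(y)}(\partial_y)\big]G.\tag{7.5}$$

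The derivatives act on $G$ only.

**Dimension three.** We first show that $M$ has three distinct eigenvalues almost everywhere. Suppose that its eigenvalues are real at every point. The identity $\int\operatorname{tr}M^2=0$ (see [5]) then forces them all to vanish. For small $t$, the map $x\mapsto x+tv(x)$ is therefore a volume preserving diffeomorphism of $\mathcal O$. So $\int|x+tv|^2$ is constant in $t$, and $v=0$, a contradiction. Thus $M$ has a nonreal pair of eigenvalues somewhere. Its discriminant is analytic, hence nonzero almost everywhere.

Fix a unit vector $\xi$. For $g\in L^2$ and $\mu\to\infty$,
$$Q(ge^{i\mu\xi\cdot x})-(g\cdot\xi)\xi\,e^{i\mu\xi\cdot x}\to0\quad\text{in }L^2.$$
For $g\in C_c^\infty$ this follows by writing the longitudinal and transverse parts as a gradient and a curl, up to $O(1/\mu)$. The general case follows by density.

Extend (7.4) bilinearly to complex fields, and take
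$$b=\mu^{-1}\operatorname{curl}(\phi\,\alpha e^{i\mu\xi\cdot x}),\qquad c=\mu^{-1}\operatorname{curl}(\phi'\alpha'e^{-i\mu\xi\cdot x}),$$
with $\phi,\phi'\in C_c^\infty$. In the limit we find that, almost everywhere,
$$\det(\xi,M^T\xi,N^T\xi)=0\quad\text{for all }\xi.$$
This polynomial identity also holds for complex $\xi$. Use an eigenbasis of $M^T$. Vectors with two nonzero coordinates show that $N^T$ preserves each coordinate plane, so it is diagonal. The vector $(1,1,1)$ then shows that $N\in\operatorname{span}(I,M)$. Both $M$ and $N$ are trace free, so $N=\rho(x)M$ with $\rho$ real.

Now (7.5) reads
$$(\rho(x)-\rho(y))\,\mathcal N_{v,v}(x,y)=0.$$
The kernel $\mathcal N_{v,v}$ is analytic on the connected set $\{x\ne y\}$. Suppose that it vanishes identically, and fix $y$ with $M=M(y)\ne0$. Its leading singularity gives $(\ell_M\otimes\ell_M)(\partial)|z|^{-1}=0$ for $z\neq0$. By Fourier transform, the irreducible polynomial $|\xi|^2$ divides $\ell_M\otimes\ell_M$, and hence divides $\ell_M$. So $\ell_M=|\xi|^2\beta$ for a constant vector $\beta$. Since $\xi\cdot\ell_M=0$, we have $\beta=0$. Then $M$ is scalar and trace free, a contradiction.

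Therefore $\mathcal N_{v,v}\ne0$ almost everywhere and $\rho$ is constant. The boundary condition gives $w=\rho v$.

**Dimension two.** Identify points and vectors with complex numbers, and set $\alpha=\bar\partial v$, $\alpha'=\bar\partial w$. The function $\alpha$ is real analytic. It is not identically zero, because $v\neq0$ vanishes on the boundary.

On real harmonic functions, $\ell_M(\partial)h=4\operatorname{Im}(\alpha\,\partial^2h)$, where $\partial^2$ on the right is the second holomorphic derivative. Hence (7.5) takes the form

$$\operatorname{Re}\big[\alpha(x)\Phi(x,y,\alpha'(y))\big]=\operatorname{Re}\big[\alpha'(x)\Phi(x,y,\alpha(y))\big],\tag{7.6}$$

where
$$\Phi(x,y,s)=\tfrac{2\pi}3\big(s\,\partial_x^2\partial_y^2G-\bar s\,\partial_x^2\bar\partial_y^2G\big)=s(x-y)^{-4}+\Phi_0(x,y,s).$$
The remainder $\Phi_0$ is real analytic on $\mathcal O\times\mathcal O$, holomorphic in $x$, and real linear in $s$.

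Fix distinct points $y_1,y_2$ with $\alpha(y_i)\neq0$, for which (7.6) holds for almost every $x$. The quotient of the two functions $\Phi(\cdot,y_i,\alpha(y_i))$ is meromorphic and nonconstant, so it is nonreal almost everywhere. The two equations (7.6) therefore determine $\alpha'$ as a real analytic function on an open set $U$ of full measure. We may assume $\alpha\ne0$ on $U$, and we put $\rho=\alpha'/\alpha$.

Let $x=y+tz$ with $y\in U$ and $t\to0$. The terms of order $t^{-3}$ in (7.6) give
$$\operatorname{Re}\big[\alpha(y)^2(\partial\rho\,z+\bar\partial\rho\,\bar z)z^{-4}\big]=0\qquad(|z|=1).$$
The two terms have different angular frequencies, so $\rho$ is locally constant on $U$.

Let $\rho_1,\rho_2$ be its values on two components. Identity (7.6), with $\alpha'(x)$ and $\alpha'(y)$ replaced by $\rho_1\alpha(x)$ and $\rho_2\alpha(y)$, holds on an open set. By analyticity it holds for all $x\ne y$, and its leading singularity gives $\rho_1=\rho_2$.

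Thus $\bar\partial(w-\rho v)=0$ for a complex constant $\rho$, and the boundary condition gives $w=\rho v$. Finally, $0=\operatorname{div}w=-(\operatorname{Im}\rho)\operatorname{curl}v$, so $\rho$ is real.

This proves (T) and completes the proof of Theorem 3.3. ∎
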